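\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{remark}[definition]{Remark}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\title{Rotating Patches with Corners for the Generalized SQG Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct simply connected, $m$-fold symmetric rotating patches with corners for the generalized SQG equations, for every sufficiently small $\alpha>0$ and all sufficiently large $m$, and we determine the exact angle. The patches are limits of a global branch that bifurcates from the disc. The proof rests on an a priori bound for the slope and a blow-up analysis at the stagnation points.
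\end{abstract}

\section{Introduction}

We study rotating patches with singular boundary for the generalized surface quasi-geostrophic (gSQG) equations
\begin{equation}\label{eq:gsqg}
\theta_t+\nabla^\perp\psi\cdot\nabla\theta=0,\qquad \psi=k*\theta,\qquad k(z)=\frac{|z|^{-\alpha}}{2\pi\alpha},
\end{equation}
in $\mathbb R^2\simeq\mathbb C$, where $\nabla^\perp=(\partial_2,-\partial_1)$. Up to a positive factor, which can be absorbed in the time variable, $\psi=(-\Delta)^{-1+\alpha/2}\theta$. The value $\alpha=1$ gives the SQG equation, and the limit $\alpha\to0$ gives the Euler equation. We take $0<\alpha<1$, so that $\nabla\psi\in C^{1-\alpha}$ whenever $\theta$ is bounded and compactly supported.

A bounded, simply connected Lipschitz domain $D$ is a \emph{V-state} with angular velocity $\Omega$ if
\[
\Psi=\psi+\frac\Omega2|z|^2,\qquad \psi=k*\mathbf 1_D,
\]
is constant on $\partial D$. The indicator function of $e^{i\Omega t}D$ is then a weak solution of \eqref{eq:gsqg}.

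For the Euler equation, $m$-fold symmetric V-states were computed by Deem and Zabusky \cite{DZ} and obtained by bifurcation from the disc by Burbea \cite{Bu}. The computations of Wu, Overman and Zabusky \cite{WOZ} and the local analysis of Overman \cite{Ov} indicate that for $m\ge3$ the branches end in patches with right-angled corners, much as Stokes waves end in a highest wave. Hassainia, Masmoudi and Wheeler \cite{HMW} continued the branches globally, and Wang, Zhang and Zhou \cite{WZZ} proved that the singular points of Lipschitz V-states are right angles. Patches with such corners were recently constructed for $m\ge12$ by Huang, Tong and Zheng \cite{HTZ}, with a fixed point argument that does not place them on a branch.

For the gSQG equations, local branches from the disc were found by Hassainia and Hmidi \cite{HH} for $\alpha<1$ and by Castro, C\'ordoba and G\'omez-Serrano \cite{CCG} for $1\le\alpha<2$. How these branches end is an open problem. De la Hoz, Hassainia and Hmidi \cite{dHHH} followed them numerically. For $\alpha=0.1$ the last patches they computed resemble the limiting Euler patches, while for $\alpha=0.5$ and $\alpha=0.9$ it was unclear whether a singularity forms. Jeon and Jeong \cite{JJ} found that for each $\alpha\in(0,1)$ there is one acute angle $\beta_\alpha$ for which the infinite sector is formally steady. It is the zero of
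\begin{equation}\label{eq:angle}
J_\alpha(\beta)=\int_0^\infty\left((1-2\xi\cos\beta+\xi^2)^{-\alpha/2}-\xi^{-\alpha}\right)d\xi .
\end{equation}
This zero is unique and lies in $(0,\pi/2)$, since $J_\alpha$ is strictly decreasing on $[0,\pi]$ with $J_\alpha(0)=1/(1-\alpha)$ and $J_\alpha(\pi/2)<0$. Bai, Xue and Xue \cite{BXX} recently constructed traveling pairs of patches of opposite sign that touch along a segment. Their method is variational and their contact angle is a different one. To our knowledge, no simply connected V-state with corners has been constructed for any $\alpha>0$.

Our result is the following. The points of $\partial D$ farthest from and closest to the origin are called crests and troughs.

\begin{theorem}\label{thm:main}
There is $\eta>0$ with the following property. Let $0<\alpha\le\eta$ and $m\ge1/\eta$, and assume that
\[
\textup{(a)}\quad \alpha\log m\le\eta\qquad\text{or}\qquad\textup{(b)}\quad\alpha\log m\ge1/\eta .
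\]
Then \eqref{eq:gsqg} has a V-state $D=\{\rho e^{i\varphi}:0\le\rho<R(\varphi)\}$, where $R$ is even, $2\pi/m$-periodic, and strictly decreasing and $C^1$ on $[0,\pi/m]$, with the following corners.
\begin{itemize}
\item In case \textup{(a)} there are exactly $m$ corners. They lie at the crests and have interior angle $\beta_\alpha$.
\item In case \textup{(b)} there are corners at all crests, at all troughs, or at both. The interior angle is $\beta_\alpha$ at a crest and $2\pi-\beta_\alpha$ at a trough.
\end{itemize}
In both cases $D$ is a uniform limit of $C^1$ V-states on a connected branch that bifurcates from the disc.
\end{theorem}

\begin{remark}
Case \textup{(b)} covers every $\alpha\le\eta$ once $m$ is large. Case \textup{(a)} covers every $m\ge1/\eta$ once $\alpha$ is small.
\end{remark}

\begin{remark}
The theorem does not cover all parameters. We do not compute $\eta$, and we do not treat larger $\alpha$, small $m$, or the window $\eta<\alpha\log m<1/\eta$. In case \textup{(b)} we do not decide which of the three alternatives occurs.
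\end{remark}

The scheme is the one used for the highest Stokes wave by Keady and Norbury \cite{KN}, Toland \cite{To}, and Amick, Fraenkel and Toland \cite{AFT}. We write the slope of the boundary as the fixed point of a positive compact operator, with a parameter $\mu$ that is inversely proportional to the smallest relative angular velocity on $\partial D$. This gives an unbounded branch of solutions. If the slope stays bounded, then $\mu$ is unbounded and a stagnation point appears in the limit.

The main difficulty is the bound for the slope, which has to hold at every distance from a point of near stagnation. We compare the kernel with the Euler kernel, one scale at a time. This leads to an Euler front whose vorticities on the two sides, as seen in the rotating frame, have sizes $(1\pm m^{-\alpha})/2$. In case (a) they are close to $1$ and $0$, as for Euler V-states with large $m$. In case (b) they are both close to $1/2$, which does not happen for those V-states. The key inequality is Lemma~\ref{lem:euler1}, which we prove by a maximum principle in the position of the source. To identify the corner we show that the strain near a stagnation point builds up to size $1/\alpha$. This turns the blown-up equation into a contraction.

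Section~\ref{sec:fixed} sets up the fixed point problem, and Section~\ref{sec:euler} contains two inequalities for the Euler kernel. We transfer them to small $\alpha$ in Section~\ref{sec:u} and bound the slope in Section~\ref{sec:slope}. The corner is analyzed in Section~\ref{sec:corner}, and Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. The comparison of the kernels is carried out in Appendix~\ref{sec:kernel}.

\section{Reduction to a fixed point problem}\label{sec:fixed}

Let $M\ge2$ be a number to be fixed in Section~\ref{sec:proof}. We always assume that $\alpha\le\eta$ and $m\ge1/\eta$, where $\eta\le1/8$ is small in terms of $M$. The positive constants $c,C$ are absolute, and $c_M,C_M$ depend only on $M$. We write $o(1)$ for a quantity that tends to zero as $\eta\to0$ with $M$ fixed, uniformly in all other variables.

A \emph{profile} is an even, $2\pi$-periodic Lipschitz function $f$ with $f(0)=0$ and $0\le f'\le M$ on $(0,\pi)$. Its height is $h=f(\pi)$, and we write $df=f'(\xi)\,d\xi$. Given a sign $\sigma=\pm1$, let
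\[
Z(x,y)=me^{(ix-\sigma y)/m},\qquad D=\{\rho e^{ix/m}:0\le\rho<me^{-\sigma f(x)/m}\}.
\]
The map $Z$ preserves angles and takes the graph of $f$ to $\partial D$. The point $Z(0,0)$ is a crest if $\sigma=1$ and a trough if $\sigma=-1$. The substitution
\begin{equation}\label{eq:reflect}
\sigma\mapsto-\sigma,\qquad f(x)\mapsto\tilde f(x)=h-f(\pi-x)
\end{equation}
only rotates and dilates $D$, so it takes V-states to V-states.

Put $\Phi=\sigma\Psi\circ Z$, $u=\partial_y\Phi$ and $v=-\partial_x\Phi$. With $\rho=|Z(x,y)|$ we have
\begin{equation}\label{eq:u}
u=e^{-2\sigma y/m}(\omega-m\Omega),\qquad \omega=-\frac m\rho\,\partial_\rho\psi .
\end{equation}
To express $v$, define
\[
K(\xi;y,s)=e^{-2\sigma s/m}\sum_{j=0}^{m-1}k\big(Z(\xi+2\pi j,y)-Z(0,s)\big),\qquad P=-\partial_\xi K,
\]
and $G(x,y;\xi,s)=K(x-\xi;y,s)-K(x+\xi;y,s)$. The function $K$ is even and $2\pi$-periodic in $\xi$. For $0<s<h$, write $\{\xi\in[-\pi,\pi]:f(\xi)<s\}=(-X(s),X(s))$. Up to a function of $y$ alone, $\sigma\psi\circ Z$ equals $\int_0^h\int_{-X(s)}^{X(s)}K(x-\xi;y,s)\,d\xi\,ds$. Differentiating in $x$ and substituting $s=f(\xi)$ gives
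\begin{equation}\label{eq:v}
v(x,y)=\int_0^\pi G(x,y;\xi,f(\xi))\,df .
\end{equation}

The Euler counterparts of $P$ and $G$ are
\[
P_0(\xi,r)=\frac1{4\pi}\frac{\sin\xi}{\cosh r-\cos\xi},\qquad
G_0(x,\xi,r)=\frac1{4\pi}\log\left(1+\frac{2\sin x\sin\xi}{\cosh r-\cos(x-\xi)}\right).
\]
Here $2P_0$ is the Poisson kernel and $G_0$ is the Green function of the strip $(0,\pi)\times\mathbb R$. Write $\langle\xi\rangle=\dist(\xi,2\pi\mathbb Z)$ and $d(\xi,r)=(\langle\xi\rangle^2+r^2)^{1/2}$. We will use that $|P_0|\le C/d$, that $\int_{\mathbb R}|P_0|\,dr\le1/2$, and that
\begin{equation}\label{eq:G0}
\frac{\sin x\sin\xi}{\cosh r-\cos(x+\xi)}\le2\pi G_0\le\frac{\sin x\sin\xi}{\cosh r-\cos(x-\xi)},\qquad x,\xi\in(0,\pi).
\end{equation}
The next lemma is proved in Appendix~\ref{sec:kernel}.

\begin{lemma}\label{lem:kernel}
For $y,s\in[0,\pi M]$ and $r=y-s$ we have $P(\xi;y,s)=(1+o(1))\,d(\xi,r)^{-\alpha}P_0(\xi,r)$.
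\end{lemma}

For $x,\xi\in(0,\pi)$, the functions $G$ and $G_0$ are the integrals of $P$ and $P_0$ over $[|x-\xi|,\langle x+\xi\rangle]\subset[0,\pi]$. Hence
\begin{equation}\label{eq:G}
(1-o(1))(x+\xi+|r|)^{-\alpha}G_0\le G\le2\,d(x-\xi,r)^{-\alpha}G_0 .
\end{equation}
In particular $0<G\le C|r|^{-\alpha}\log(1+4/r^2)$, and so
\begin{equation}\label{eq:vcrude}
0\le v\le C\min(1,h^{1/2})\qquad\text{on }[0,\pi]\times[0,h].
\end{equation}

A \emph{solution} is a profile with $h>0$ for which $D$ is a V-state. This means that $f'u=v$ almost everywhere on the graph, for some $\Omega$. The functions $u$ and $v$ are continuous and $v>0$ for $0<x<\pi$. On the graph of a solution we therefore have
\begin{equation}\label{eq:slope}
u\ge v/M>0,\qquad f'=v/u>0\qquad\text{for }0<x<\pi,
\end{equation}
and $f'$ is continuous there.

Now take $\sigma=1$ and let $\mathcal C$ be the cone of nonnegative functions in $C[0,\pi]$. To $p\in\mathcal C$ we associate the profile with $f'=\min(p,M)$ on $(0,\pi)$, and we set
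\[
T(\mu,p)(x)=\frac{\mu e^{2f(x)/m}\,v(x,f(x))}{1+\mu\big(\omega(x,f(x))-\min_\xi\omega(\xi,f(\xi))\big)},\qquad\mu\ge0 .
\]
Neither $v$ nor $\omega$ depends on $\Omega$. Suppose that $p=T(\mu,p)$ and $0<\|p\|_\infty\le M$. By \eqref{eq:u}, $f$ is then a solution with $m\Omega=\min_\xi\omega(\xi,f(\xi))-1/\mu$, and
\begin{equation}\label{eq:mu}
0<\min_x u(x,f(x))\le1/\mu .
\end{equation}
Moreover $p(0)=p(\pi)=0$, so $\partial D$ is $C^1$.

\begin{proposition}\label{prop:branch}
There are $\mu_1>0$ and an unbounded connected set $\mathcal S\subset[0,\infty)\times\mathcal C$ that consists of the point $(\mu_1,0)$ and of pairs $(\mu,p)$ with $p=T(\mu,p)\ne0$.
\end{proposition}

\begin{proof}
By Dancer's theorem \cite{Da}, this conclusion holds under the following hypotheses. The map $T:[0,\infty)\times\mathcal C\to\mathcal C$ is continuous and compact, and $T(0,p)=0$. As $p\to0$, we have $\|T(\mu,p)-\mu\mathcal Lp\|/\|p\|\to0$ locally uniformly in $\mu$, where $\mathcal L$ is a compact positive linear operator. Finally, there is exactly one $\mu_1>0$ for which $p=\mu_1\mathcal Lp$ has a nonzero solution in $\mathcal C$.

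Here $\alpha$ and $m$ are fixed. The functions $v$ and $\omega$ are components of $\nabla\psi$, up to smooth factors. Now $\nabla\psi$ is bounded in $C^{1-\alpha}$ and depends continuously on $f$ in the uniform norm, so $T$ is continuous and compact. Since $K\le C_{\alpha,m,M}\langle\xi\rangle^{-\alpha}$, formula \eqref{eq:v} gives the linearization, with
\[
\mathcal Lp(x)=\int_0^\pi G(x,0;\xi,0)p(\xi)\,d\xi .
\]
This kernel is positive, symmetric and weakly singular. Moreover $\mathcal Lp$ is the convolution of the odd extension of $p$ with an even function, so $\sin x$ is an eigenfunction, with an eigenvalue $1/\mu_1>0$. Pairing with $\sin x$ shows that no other eigenvalue has an eigenfunction in $\mathcal C$.
\end{proof}

\section{Two inequalities for the Euler kernel}\label{sec:euler}

Let $f$ be a profile and fix $x\in(0,\pi)$ with $y=f(x)>0$. Define
\[
b(\xi,s)=\int_0^xG_0(x',\xi,s)\,dx',\qquad q(\xi,s)=\int_0^yy'\,\partial_xG_0(x,\xi,y'-s)\,dy',
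\]
where
\begin{equation}\label{eq:dG}
\partial_xG_0=P_0(\xi+x,r)+P_0(\xi-x,r)=\frac1{2\pi}\,\frac{\sin\xi\,(\cosh r\cos x-\cos\xi)}{(\cosh r-\cos(\xi-x))(\cosh r-\cos(\xi+x))}.
\end{equation}
In integrals with respect to $\xi$, the functions $b$ and $q$ are evaluated at $s=f(\xi)$.

\begin{lemma}\label{lem:euler1}
Let $x\le\pi/2$. Then $q\ge0$ for $x<\xi<\pi$, and
\[
\frac{y^2}4+\int_0^x\Big(q+\frac b2\Big)df\ge0 .
\]
If $x\le\min(y,\pi/4)$, the left-hand side is at least $cy^2$.
\end{lemma}

\begin{proof}
The first statement follows from \eqref{eq:dG}. The displayed expression equals $\int_0^xQ\,df$, where
\[
Q(\xi,s)=q+\frac{b+s_+}2 .
\]
Let $\chi(s)=s\mathbf 1_{(0,y)}(s)$, and let $\hat\chi$ be the bounded harmonic function in $(0,\pi)\times\mathbb R$ with boundary values $\chi$ at $\xi=0$ and $0$ at $\xi=\pi$. In the strip $0<\xi<x$ we have
\[
2q(\xi,s)=\hat\chi(x+\xi,s)-\hat\chi(x-\xi,s).
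\]
In the same strip, $-\Delta b$ and $\Delta s_+$ both equal length measure on $\{s=0\}$. So $Q$ is harmonic there and bounded below. Its boundary values are
\[
2Q(0,s)=s_+,\qquad 2Q(x-,s)=\hat\chi(2x,s)+b+s_+-\chi\ge\hat\chi(2x,s)\ge0,
\]
and they are attained continuously except at $(x,y)$. By the Phragm\'en--Lindel\"of principle, $Q\ge0$.

Now let $x\le\min(y,\pi/4)$. Since $P_0(2x,r)\ge c/x$ for $|r|\le x$, we have $\hat\chi(2x,s)\ge cy$ for $y/4\le s\le y$. Thus $Q\ge cy$ on both sides of the strip in this range of $s$. The strip has width at most $y$, so these two segments have harmonic measure at least $c$ from every point with $y/2\le s\le y$. Hence $Q\ge cy$ at all such points, and $\int_0^xQ\,df\ge cy^2$.
\end{proof}

The second inequality is needed only in case (a). It is a quantitative form of the monotonicity of the stream function divided by $y$, which is due to Huang, Tong and Zheng \cite{HTZ}. Let
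\[
E=\int_0^\pi e^{-f(\xi)}\sin\xi\,df .
\]

\begin{lemma}\label{lem:euler2}
If $x\ge\pi/2$, then $y^2/2+\int_0^\pi(q+b)\,df\ge cE$.
\end{lemma}

\begin{proof}
We work on the cylinder $(\mathbb R/2\pi\mathbb Z)\times\mathbb R$ and let $(x,y)$ vary for the moment. Put $N_0=\{0<y<f(x)\}$ and
\[
\phi(x,y)=\frac1{4\pi}\int_{N_0}\log\big(\cosh(y-s)-\cos(x-\xi)\big)\,d\xi\,ds+\text{const},\qquad\phi(0,0)=0 .
\]
Then $\Delta\phi=\mathbf 1_{N_0}$ and, as in \eqref{eq:v}, $-\partial_x\phi=\int_0^\pi G_0(x,\xi,y-f(\xi))\,df$.

The function $W=y\,\partial_y\phi-\phi$ is continuous and bounded for $y\ge0$, and $\partial_yW=y\,\partial_y^2\phi$. Integrating this from $0$ to $f(x)$ shows that $W(x,f(x))$ is the expression in the lemma. For $y>0$ we have, in the weak sense,
\[
\Delta W-\frac2y\,\partial_yW=y\,\partial_y\mathbf 1_{N_0}-\mathbf 1_{N_0}\le0 .
\]
The boundary value $W(x,0)=-\phi(x,0)$ is nonnegative and nondecreasing on $[0,\pi]$, and $W(\pi/3,0)\ge cE$ by \eqref{eq:G0}.

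The operator $\Delta-\frac2y\partial_y$ annihilates $1$, $y^3$ and $(1+y)e^{-y}\cos x$. The minimum principle, with a small multiple of $y^3$ as a barrier at infinity, gives
\[
W(x,y)\ge\frac23\,W(\pi/3,0)\Big(\frac12-(1+y)e^{-y}\cos x\Big),
\]
since this holds at $y=0$. For $\pi/2\le x\le\pi$ the right-hand side is at least $W(\pi/3,0)/3$.
\end{proof}

\section{Bounds for $u$}\label{sec:u}

In this section $f$ is a solution. Let $A=Z(\{y>f(x)\})$ and $N=Z(\{0<y<f(x)\})$. Up to null sets, $A$ is $D$ if $\sigma=1$ and the complement of $D$ if $\sigma=-1$, while $N$ is the symmetric difference of $D$ and the disc $\{|z|<m\}$. Away from the origin $\Delta k=\frac\alpha{2\pi}|z|^{-2-\alpha}$. Hence
\begin{equation}\label{eq:lap}
\sigma\Delta\psi(z)=\frac\alpha{2\pi}\int_A|z-z'|^{-2-\alpha}\,dz',\qquad z\notin\overline A .
\end{equation}
For $\sigma=-1$ this follows from the divergence theorem, since the flux of $\nabla k$ through large circles tends to zero.

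\begin{lemma}\label{lem:small}
We have $2\Omega=m^{-\alpha}+o(1)$. Moreover, there is $h_M>0$, depending only on $M$, such that $h\le h_M$ implies $u\ge c_M$ on the graph and $f'\le1$.
\end{lemma}

\begin{proof}
Let $\kappa_\alpha$ be the boundary value of $-\partial_\rho\psi$ for the unit disc. By dominated convergence $\kappa_\alpha\to1/2$ as $\alpha\to0$. We first show that
\begin{equation}\label{eq:omega}
|\omega-m^{1-\alpha}\kappa_\alpha|\le C_Mh^{1-\alpha}\qquad\text{for }0\le y\le h .
\end{equation}
For the disc $\{|z|<m\}$, formula \eqref{eq:lap} gives $|\Delta\psi|\le|\rho-m|^{-\alpha}$ on both sides of the circle. Integrating $\partial_\rho(\rho\,\partial_\rho\psi)=\rho\Delta\psi$ proves \eqref{eq:omega} for the disc. For the contribution of $N$, let $\rho'=|z'|$. The identity $2z\cdot(z-z')=\rho^2-\rho'^2+|z-z'|^2$ gives
\[
|\partial_\rho k(z-z')|\le C|\rho-\rho'|\,|z-z'|^{-2-\alpha}+Cm^{-1}|z-z'|^{-\alpha}.
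\]
The integral of this over the circle of radius $\rho'$ is at most $C(|\rho-\rho'|^{-\alpha}+1)$. Since $N$ lies in an annulus of width $2h$, we obtain \eqref{eq:omega}.

Next, $\Phi(\pi,h)=\Phi(0,0)$ gives $\int_0^hu(\pi,y)\,dy=\int_0^\pi v(x,0)\,dx$. By \eqref{eq:v} and \eqref{eq:G} this lies in $[0,Ch]$, so $|u(\pi,y)|\le C$ for some $y\in[0,h]$. Now \eqref{eq:u} and \eqref{eq:omega} give $|\Omega-m^{-\alpha}\kappa_\alpha|\le C_M/m$. They also show that the oscillation of $u$ on the graph is at most $C_Mh^{1-\alpha}$.

Finally $G\ge c_M\sin x\sin\xi$. On the graph we therefore have
\[
\int_0^\pi uf'\sin x\,dx=\int_0^\pi v\sin x\,dx\ge c_M\int_0^\pi f'\sin x\,dx,
\]
so the maximum of $u$ there is at least $c_M$. If $h$ is small it follows that $u\ge c_M/2$ on the graph, and then $f'\le1$ by \eqref{eq:vcrude}.
\end{proof}

We measure the strain at distance $x$ from $Z(0,0)$ by
\[
S(x)=x^\alpha\int_x^{3\pi/4}\xi^{-1-\alpha}\,df,
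\]
with $S(x)=0$ for $x\ge3\pi/4$.

\begin{lemma}\label{lem:lap}
Let $0<x<\pi$ and $z=Z(x',y')$, where $0\le x'\le x$ and $0\le y'\le h$. Then
\begin{equation}\label{eq:N}
\int_{N\cap\{|z'-z|>x\}}|z-z'|^{-2-\alpha}\,dz'\le C_Mx^{-\alpha}(1+S(x)).
\end{equation}
If $x'=x$ and $y'<f(x)$, then
\[
x^\alpha\sigma\Delta\Psi(z)\ge\frac{1+\sigma(x/m)^\alpha}2-o(1)(1+S(x)).
\]
\end{lemma}

\begin{proof}
Write $z'=Z(\xi,s)$ with $|\xi|\le\pi m$. The part of $N$ with $|\xi|\le2x$ has area at most $C_Mx^2$. On the rest $|z-z'|\ge c|\xi|$, so it contributes at most $C\int_x^\infty f(\xi)\xi^{-2-\alpha}d\xi$. Integration by parts on $(x,3\pi/4)$ and the bound $f\le\pi M$ give \eqref{eq:N}.

For the second statement, restrict the integral in \eqref{eq:lap} to $|z'-z|>x$ and write $A=A_0\setminus N$, where $A_0=Z(\{y>0\})$. By \eqref{eq:N}, removing $N$ costs at most $C_M\alpha x^{-\alpha}(1+S)$.

If $\sigma=1$, then $A_0$ is a disc whose closure contains $z$. It contains a fraction at least $1/2-C\varrho/m$ of the circle of radius $\varrho\le m$ about $z$. So it contributes at least $(x^{-\alpha}-m^{-\alpha})/2-C\alpha$. If $\sigma=-1$, then $A_0$ is the exterior of a disc. The fraction is at least $1/2$, and it equals $1$ for $\varrho\ge3m$. So the contribution is at least $(x^{-\alpha}+(3m)^{-\alpha})/2$. In both cases we conclude by adding $2\sigma\Omega=\sigma m^{-\alpha}+o(1)$.
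\end{proof}

Fix $x\in(0,\pi)$ and $y=f(x)$, and let $b$ and $q$ be as in Section~\ref{sec:euler}. For $\xi\in(0,\pi)$ put
\[
\lambda=\max(x,\xi),\qquad d\nu=(x/\lambda)^\alpha\,df,\qquad B=\int_0^\pi b\,d\nu,\qquad \ell=\int_{(0,\pi)\cap\{|\xi-x|\le x/2\}}df .
\]
The weight $(x/\lambda)^\alpha$ is not close to $1$ when $x$ is very small. However, it equals $1$ on $(0,x)$, and for $x\le\pi/2$ this is the only range where $q$ can be negative.

\begin{lemma}\label{lem:main}
With $S=S(x)$ we have
\[
x^\alpha y\,u(x,y)\ge(1-o(1))B+\int_0^\pi q\,d\nu+\big(1+\sigma(x/m)^\alpha\big)\frac{y^2}4-o(1)\Big(y^2(1+S)+y\sqrt{x\ell}\Big).
\]
\end{lemma}

\begin{proof}
Integrate $y'\partial_y^2\Phi(x,y')$ over $0<y'<y$. Since $\Phi(x,y)=\Phi(0,0)$, this gives
\begin{equation}\label{eq:identity}
y\,u(x,y)=\int_0^xv(x',0)\,dx'+\int_0^yy'\,\partial_xv(x,y')\,dy'+\int_0^yy'e^{-2\sigma y'/m}\,\sigma\Delta\Psi(Z(x,y'))\,dy' .
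\end{equation}
The second derivatives grow at most like $(y-y')^{-\alpha}$, so the integrals converge.

Multiply \eqref{eq:identity} by $x^\alpha$. The third term is handled by Lemma~\ref{lem:lap}. The first term is at least $(1-o(1))B$ by \eqref{eq:v} and \eqref{eq:G}, because $x'+\xi+f(\xi)\le C_M\lambda$. In the second term,
\[
\partial_xv(x,y')=\sum_\pm\int_0^\pi P(\xi\pm x;y',f(\xi))\,df .
\]
For both signs, $d=d(\xi\pm x,y'-f(\xi))$ satisfies $|\xi-x|\le d\le C_M\lambda$. Hence $c_M\le\lambda/d\le1+x/|\xi-x|$, and Lemma~\ref{lem:kernel} gives
\[
\big|x^\alpha P-(x/\lambda)^\alpha P_0\big|\le o(1)\,(x/\lambda)^\alpha\Big(1+\frac x{|\xi-x|}\Big)^{1/4}|P_0| .
\]
The second term is thus $\int_0^\pi q\,d\nu$ plus an error, which we estimate in two parts.

Where $|\xi-x|\ge x/2$ we have $|P_0|\le C/\lambda$. This part of the error is at most $o(1)\,y^2\int_0^\pi\lambda^{-1}d\nu=o(1)\,y^2(1+S)$. Where $|\xi-x|\le x/2$ we use $\int|P_0|\,dr\le1/2$. This part is at most
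\[
o(1)\,y\int_{|\xi-x|\le x/2}\Big(\frac x{|\xi-x|}\Big)^{1/4}df\le o(1)\,y\sqrt{x\ell},
\]
by the Cauchy--Schwarz inequality and $f'\le M$.
\end{proof}

Suppose that $x\le\pi/2$ and that $f(\xi)\le H\xi$ on $[0,\pi]$. Then \eqref{eq:G0} gives
\begin{equation}\label{eq:B}
B\ge c_HB_*,\qquad B_*:=x^2\int_0^\pi\frac{\sin\xi}{\lambda^2}\,d\nu\ge c_H\big(y^2+x\ell+x^2S\big),
\end{equation}
where $c_H$ depends only on $H$. For the term $y^2$ we used $\int_0^x\xi\,df\ge y^2/(2H)$. Similarly, $\min(\xi,\pi-\xi)\ge\min(f,h-f)/M$ gives
\begin{equation}\label{eq:E}
E\ge ce^{-h}h^2/M .
\end{equation}

\begin{proposition}\label{prop:u}
Let $f$ be a solution and $y=f(x)$.
\begin{enumerate}
\item Assume that $\sigma=1$ or that \textup{(b)} holds. For $0<x\le\pi/2$,
\[
x^\alpha y\,u(x,y)\ge\frac B3+\int_x^\pi q\,d\nu+cy^2\,\mathbf 1_{\{x\le\min(y,\pi/4)\}},
\]
and all three terms are nonnegative.
\item Assume that $\sigma=1$, that \textup{(a)} holds and that $h\ge h_M$. Then $y\,u(x,y)\ge cE$ for $\pi/2\le x\le\pi$.
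\end{enumerate}
\end{proposition}

\begin{proof}
In the first part $\sigma(x/m)^\alpha\ge-o(1)$. By \eqref{eq:B} with $H=M$ and by $y\le Mx$, all errors in Lemma~\ref{lem:main} are $o(1)B$. Hence
\[
x^\alpha yu\ge(1-o(1))B+\int_0^\pi q\,d\nu+\frac{y^2}4 .
\]
Since $d\nu=df$ on $(0,x)$, the claim follows from Lemma~\ref{lem:euler1}.

In the second part $x^\alpha$, $(x/\lambda)^\alpha$ and $(x/m)^\alpha$ are all $1+o(1)$, while $b$, $|q|$, $y$, $\ell$ and $S$ are at most $C_M$. Lemmas~\ref{lem:main} and~\ref{lem:euler2} give $yu\ge cE-o(1)$. The error is absorbed because $E\ge c_M$ by \eqref{eq:E}. The endpoint $x=\pi$ follows by continuity.
\end{proof}

\section{Bounds for the slope}\label{sec:slope}

We now show that the bound $f'\le M$ improves itself.

\begin{proposition}\label{prop:slope}
Assume \textup{(a)} or \textup{(b)}. Every solution with $\sigma=1$ satisfies $f'\le C_0M^{2/3}$, where $C_0$ is an absolute constant.
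\end{proposition}

\begin{proof}
By Lemma~\ref{lem:small} we may assume that $h\ge h_M$. Let $x_*=\pi$ in case (a) and $x_*=\pi/2$ in case (b). In case (b) all the steps below apply to both signs $\sigma$, hence also to the profile $\tilde f$ in \eqref{eq:reflect}. It is therefore enough to bound $f'$ on $(0,x_*]$.

We evaluate $u$ and $v$ at $(x,y)$, where $y=f(x)$, and we write $r=y-f(\xi)$. Since $\lambda\le x+|\xi-x|$, formulas \eqref{eq:v} and \eqref{eq:G} give
\begin{equation}\label{eq:vupper}
x^\alpha v\le2\int_0^\pi\Big(1+\frac x{d(x-\xi,r)}\Big)^\alpha G_0(x,\xi,r)\,d\nu .
\end{equation}

\emph{Step 1: small $x$.} Suppose that $x\le\pi/4$ and $x\le y\le1$. The part of \eqref{eq:vupper} with $\xi\le2y$ is at most
\[
C\int_{\mathbb R}\Big(1+\frac y{|r|}\Big)^{1/2}\log\Big(1+\frac{8y^2}{r^2}\Big)dr\le Cy .
\]
For $\xi\ge2y$ put $\Lambda(r)=\cosh r-1+\xi^2$. Then $G_0\le Cx\sin\xi/\Lambda(r)$ by \eqref{eq:G0}, and $\partial_xG_0(x,\xi,r')\ge c\sin\xi/\Lambda(r')$ for all $r'$ by \eqref{eq:dG}. Since $y\le\min(1,\xi)$, we have $\Lambda(r')\le C\Lambda(r)$ whenever $|r'-r|\le y$. It follows that $G_0\le Cxq/y^2\le Cq/y$. By Proposition~\ref{prop:u},
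\[
x^\alpha v\le\frac Cy\Big(y^2+\int_x^\pi q\,d\nu\Big)\le Cx^\alpha u .
\]
So there is an absolute constant $L\ge2$ such that $f'(x)\le L$ whenever $x\le\pi/4$ and $x\le f(x)\le1$. As $f(0)=0$, this implies
\[
f(x)\le Lx\qquad\text{for }x\le x_0:=1/L .
\]

\emph{Step 2: the height.} For $x_0\le x\le\pi/2$ we have $B\ge cE$ by \eqref{eq:G0}. Proposition~\ref{prop:u} thus gives $yu\ge cE$ on all of $[x_0,x_*]$. Together with \eqref{eq:vcrude} this yields $f'/f\le C/E$ there.

Suppose that $f(x_1)=1$ for some $x_1<x_*$. By Step 1, $x_1\ge x_0$, and the points with $1/2\le f(\xi)\le1$ satisfy $x_0/2\le\xi\le x_1$. At these points $\sin\xi\ge c(\pi-x_1)$, so $E\ge c(\pi-x_1)$. Therefore
\[
\log f(x_*)\le C(\pi-x_1)/E\le C .
\]
In every case $f(x_*)\le C$. In case (b) we have $h=f(\pi/2)+\tilde f(\pi/2)$, so $h\le C$ in both cases. With Step 1 it follows that $f(\xi)\le H\xi$ on $[0,\pi]$ for an absolute constant $H$. In particular \eqref{eq:B} holds with absolute constants.

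\emph{Step 3: the slope for $x\le\pi/2$.} Where $|\xi-x|\ge x/2$, the integrand in \eqref{eq:vupper} is at most $Cx\sin\xi/\lambda^2$. Elsewhere it is at most $C(x/|r|)^{1/2}$, and $r$ ranges over an interval of length $\ell$. Hence
\[
x^\alpha v\le C\big(B_*/x+\sqrt{x\ell}\big)\le C\big(B_*/x+\sqrt{B_*}\big).
\]
On the other hand $x^\alpha yu\ge cB_*$ and $B_*\ge cy^2$. We conclude that $f'\le C(y/x+y/\sqrt{B_*})\le C$. This finishes case (b).

\emph{Step 4: the slope for $x\ge\pi/2$ in case \textup{(a)}.} From $\sin x\le\sin\xi+|x-\xi|$ we get
\[
G_0\le C\log\Big(1+\frac{C\sin\xi}{|r|}\Big)\le C\Big(\frac{\sin\xi}{|r|}\Big)^{1/3}.
\]
By \eqref{eq:G}, H\"older's inequality and $h_M\le h\le C$,
\[
v\le C\int_0^\pi(\sin\xi)^{1/3}|r|^{-1/3-\alpha}\,df\le CE^{1/3}h^{1/3-\alpha}\le C(Eh)^{1/3}.
\]
Since $hu\ge cE$, inequality \eqref{eq:E} gives $f'\le C(h^2/E)^{2/3}\le CM^{2/3}$.
\end{proof}

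\section{Analysis of the corner}\label{sec:corner}

In this section $f$ is a solution, for either sign $\sigma$, with $u(0,0)=0$. Since $v(0,0)=0$ by symmetry, $\nabla\Psi$ vanishes at $z_0=Z(0,0)$. We first show that the strain is large.

\begin{lemma}\label{lem:strain}
We have $\liminf_{x\to0}S(x)\ge c_M/\alpha$.
\end{lemma}

\begin{proof}
Let $x\le\pi/2$, $z=Z(x,f(x))$ and $\delta=|z-z_0|$, so that $x/2\le\delta\le C_Mx$. By \eqref{eq:v}, \eqref{eq:G0} and \eqref{eq:G},
\[
v(x,f(x))\ge c_Mx^{1-\alpha}S(x).
\]

To bound $u$ we estimate $\nabla\Psi(z)-\nabla\Psi(z_0)$. The rotation and the part of $D$ within distance $2\delta$ of $z_0$ contribute at most $C_M\delta^{1-\alpha}$. The potential of the rest of $D$ has a Hessian that varies by at most $C\delta^{-\alpha}$ on the segment from $z_0$ to $z$. At $z_0$ this Hessian is the integral over $D\cap\{\varrho>2\delta\}$ of
\[
\nabla^2k=\frac{(2+\alpha)\,e\otimes e-\mathrm{Id}}{2\pi\varrho^{2+\alpha}},\qquad z'=z_0+\varrho e,\quad|e|=1 .
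\]
By \eqref{eq:N}, replacing $D$ by the disc $\{|z'|<m\}$ changes the integral by at most $C_Mx^{-\alpha}(1+S)$. For $\varrho\le2m$, the disc meets the circle of radius $\varrho$ about $z_0$ in an arc that differs from a half circle by an angle $O(\varrho/m)$. Over a half circle the numerator integrates to $\frac{\pi\alpha}2\mathrm{Id}$. So the disc contributes at most
\[
C\int_{2\delta}^{2m}\Big(\alpha+\frac\varrho m\Big)\varrho^{-1-\alpha}\,d\varrho\le C\delta^{-\alpha}.
\]
Altogether $u(x,f(x))\le C_Mx^{1-\alpha}(1+S)$.

By \eqref{eq:slope} we get $f'\ge c_MS/(1+S)$, and hence
\[
-xS'=f'-\alpha S\ge S\Big(\frac{c_M}{1+S}-\alpha\Big).
\]
Since $S>0$, this differential inequality gives $\liminf_{x\to0}S\ge c_M/\alpha-1$.
\end{proof}

Next we classify the possible blow-up limits. For an even Lipschitz function $g$ with $g(0)=0$, write $\gamma(\xi)=(\xi,g(\xi))$ and define, for $x>0$,
\begin{align*}
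U(x)&=\int_0^\infty\big(k(\gamma(x)-\gamma(\xi))+k(\gamma(x)-\gamma(-\xi))-2k(\gamma(\xi))\big)\,d\xi,\\
V(x)&=\int_0^\infty\big(k(\gamma(x)-\gamma(\xi))-k(\gamma(x)-\gamma(-\xi))\big)\,g'(\xi)\,d\xi .
\end{align*}

\begin{lemma}\label{lem:liouville}
Assume that $0\le g'\le M$ and $g'U=V$ almost everywhere on $(0,\infty)$, and that
\begin{equation}\label{eq:gstrain}
x^\alpha\int_x^\infty\xi^{-1-\alpha}g'(\xi)\,d\xi\ge\frac{c_M}\alpha\qquad\text{for all }x>0 .
\end{equation}
Then $U>0$ and $g(x)=\cot(\beta_\alpha/2)|x|$.
\end{lemma}

\begin{proof}
The functions $U$ and $V$ are continuous and $V>0$. So $U\ge V/M>0$, and $g'=V/U$ is continuous on $(0,\infty)$. Let $\delta=\osc g'$, where all oscillations are taken over $(0,\infty)$. Put $a(x)=g(x)/x$, so that $\osc a\le\delta$, and
\[
I(x)=x^\alpha\int_x^\infty\frac{g(\xi)}{|\gamma(\xi)|^{2+\alpha}}\,d\xi=\int_1^\infty\frac{a(x\xi)}{(1+a(x\xi)^2)^{1+\alpha/2}}\,\frac{d\xi}{\xi^{1+\alpha}} .
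\]
Then $\osc I\le C_M\delta/\alpha$. Integration by parts in \eqref{eq:gstrain} gives $I\ge c_M/\alpha$. We claim that
\begin{equation}\label{eq:UV}
\pi x^{\alpha-1}U=aI+U_0,\qquad\pi x^{\alpha-1}V=I+V_0,
\end{equation}
where $|U_0|+|V_0|\le C_M$ and $\osc U_0+\osc V_0\le C_M\delta$.

The values of $U_0$ and $V_0$ at $x$ equal their values at $1$ for the rescaled function $g(x\,\cdot)/x$. The derivatives of any two such rescalings differ by at most $\delta$. So we may take $x=1$. We must show that each term other than $aI$ and $I$ is bounded, and that it changes by at most $C_M\delta$ when $g'$ is changed by at most $\delta$.

For $\xi\le2$ we subtract the constant $1/(2\pi\alpha)$ from $k$, which does not affect $U$ or $V$. The result is bounded by $C_M|z|^{-1/2}$ for the arguments $z$ that occur. When $g'$ is changed, the values of $k$ change by at most $C_M\delta(|1-\xi|^{-\alpha}+\xi^{-\alpha})$. So the range $\xi\le2$ has both properties.

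For $\xi\ge2$ and $\zeta=\gamma(\pm\xi)$, Taylor's formula gives
\[
k(\gamma(1)-\zeta)=k(\zeta)+\frac{\gamma(1)\cdot\zeta}{2\pi|\zeta|^{2+\alpha}}+\int_0^1(1-\tau)\,\nabla^2k(\zeta-\tau\gamma(1))[\gamma(1),\gamma(1)]\,d\tau .
\]
The remainder is at most $C_M\xi^{-2}$ and changes by at most $C_M\delta\xi^{-2}$. After adding the harmless range $1\le\xi\le2$, the linear terms contribute $a(1)I(1)$ to $\pi U$. Their contribution to $\pi V$ is
\[
\int_1^\infty\frac{\xi g'(\xi)}{|\gamma(\xi)|^{2+\alpha}}\,d\xi=I(1)+\alpha\int_1^\infty\big(\Theta(a(\xi))-\Theta(a(1))\big)\frac{d\xi}{\xi^{1+\alpha}},\qquad\Theta'(a)=(1+a^2)^{-1-\alpha/2}.
\]
Here we used $\xi g'-g=\xi^2a'$ and integrated by parts. The last term has absolute value at most $\delta$. This proves the claim.

By \eqref{eq:UV}, the equation $g'U=V$ reads
\[
ag'=F,\qquad F=1+\frac{V_0-g'U_0}I .
\]
The bounds above give $|F-1|\le C_M\alpha$ and $\osc F\le C_M\alpha\delta$. Since $gg'=xF$, the function $a(x)^2=2x^{-2}\int_0^x\xi F(\xi)\,d\xi$ is an average of $F$ and satisfies the same two bounds. Therefore
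\[
\delta=\osc(F/a)\le C_M\alpha\delta,
\]
and $\delta=0$ because $\alpha$ is small.

Thus $g(x)=a|x|$ with a constant $a=\cot(\beta/2)$, where $0<\beta<\pi$. For this function
\[
0=aU(1)-V(1)=2a\int_0^\infty\big(k(\gamma(1)-\gamma(-\xi))-k(\gamma(\xi))\big)\,d\xi=\frac{a\,J_\alpha(\beta)}{\pi\alpha(1+a^2)^{\alpha/2}},
\]
so $\beta=\beta_\alpha$.
\end{proof}

\begin{proposition}\label{prop:corner}
If $f$ is a solution with $u(0,0)=0$, then $f'(x)\to\cot(\beta_\alpha/2)$ as $x\to0^+$.
\end{proposition}

\begin{proof}
Now $\alpha$ and $m$ are fixed. The function $z'\mapsto\nabla k(z-z')-\nabla k(z_0-z')$ is integrable on $\mathbb R^2$. Its integral is zero by the divergence theorem. For both signs $\sigma$ we therefore have
\begin{equation}\label{eq:grad}
\sigma\nabla\Psi(z)=\int_A\big(\nabla k(z-z')-\nabla k(z_0-z')\big)\,dz'+\sigma\Omega(z-z_0).
\end{equation}

Let $\epsilon_n\to0$. Along a subsequence, $f(\epsilon_nx)/\epsilon_n$ converges locally uniformly to a function $g$, and the derivatives converge weakly-$*$. The differential of $Z$ at the origin is an isometry. Up to this isometry, the indicator functions of $(A-z_0)/\epsilon_n$ converge almost everywhere to that of $\{y>g(x)\}$.

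Rescale \eqref{eq:grad} and pass to the limit. Integrating the vertical component first in the vertical direction, and the horizontal component first in the horizontal direction, we get
\[
\epsilon_n^{\alpha-1}u(\epsilon_nx,f(\epsilon_nx))\to U(x),\qquad\epsilon_n^{\alpha-1}v(\epsilon_nx,f(\epsilon_nx))\to V(x)
\]
locally uniformly. Hence $g'U=V$. Since $\xi^{-1-\alpha}$ is integrable at infinity, Lemma~\ref{lem:strain} gives \eqref{eq:gstrain}. By Lemma~\ref{lem:liouville} and \eqref{eq:slope},
\[
f'(\epsilon_n)\to V(1)/U(1)=\cot(\beta_\alpha/2).
\]
The limit does not depend on the sequence, which proves the proposition.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $M$ with $C_0M^{2/3}\le M/2$, and then take $\eta$ so small that all the results above hold. Let $\sigma=1$, and let $\mathcal S$ be the set from Proposition~\ref{prop:branch}.

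By Proposition~\ref{prop:slope}, no point of $\mathcal S$ has $M/2<\|p\|_\infty\le M$. Since $\mathcal S$ is connected and contains $(\mu_1,0)$, we have $\|p\|_\infty\le M/2$ on all of $\mathcal S$. So every point of $\mathcal S$ other than $(\mu_1,0)$ gives a noncircular $C^1$ V-state, and $\mathcal S$ contains a sequence with $\mu_n\to\infty$.

By \eqref{eq:mu} and Lemma~\ref{lem:small}, the corresponding heights exceed $h_M$ for large $n$, and the angular velocities are bounded. Along a subsequence the profiles converge uniformly to a profile $f$ with $h\ge h_M$, and the functions $\Psi$ converge in $C^1_{\mathrm{loc}}$. Thus $f$ is a solution, and by \eqref{eq:mu} the function $u$ vanishes somewhere on its graph.

By \eqref{eq:slope}, $f'$ is continuous and positive on $(0,\pi)$, and the zeros of $u$ on the graph can only lie at $x=0$ and $x=\pi$. In case (a) the second part of Proposition~\ref{prop:u} excludes $x=\pi$.

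At an endpoint where $u>0$ we have $f'=v/u\to0$, so the boundary is $C^1$ there. If $u(0,0)=0$, Proposition~\ref{prop:corner} gives $f'(0^+)=\cot(\beta_\alpha/2)$. Since $Z$ preserves angles, $D$ then has interior angle $\beta_\alpha$ at every crest. If $u(\pi,h)=0$, we apply Proposition~\ref{prop:corner} to $\tilde f$ with $\sigma=-1$. The complement of $D$ then has angle $\beta_\alpha$ at every trough. The theorem follows with $R(\varphi)=me^{-f(m\varphi)/m}$.
\end{proof}

\appendix

\section{Comparison of the kernels}\label{sec:kernel}

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
Both $P$ and $P_0$ are odd and $2\pi$-periodic in $\xi$, so we may take $0<\xi<\pi$. For $-m/2<j\le m/2$ let
\[
\rho_j^2=2m^2\Big(\cosh\frac rm-\cos\frac{\xi+2\pi j}m\Big),\qquad T_j=\frac m{2\pi\rho_j^2}\sin\frac{\xi+2\pi j}m .
\]
Then $|Z(\xi+2\pi j,y)-Z(0,s)|=e^{-\sigma(y+s)/(2m)}\rho_j$, and hence
\[
P=(1+o(1))\tilde P,\qquad\tilde P=\sum_j\rho_j^{-\alpha}T_j .
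\]
The factorization of $\zeta^m-1$ gives $\prod_j(\rho_j/m)^2=2(\cosh r-\cos\xi)$. Taking the logarithmic derivative in $\xi$ shows that $\sum_jT_j=P_0$.

We have $cd\le\rho_0\le Cd$, and $c|j|\le\rho_j\le C_M|j|$ for $j\ne0$. Also $|\partial_\xi\rho_j|\le1$, $|T_j|\le C/\rho_j$ and $|\partial_\xi T_j|\le C/\rho_j^2$. It follows that
\[
\Big|\partial_\xi\sum_{j\ne0}T_j\Big|\le C,\qquad
\Big|\partial_\xi\sum_{j\ne0}(\rho_j^{-\alpha}-1)T_j\Big|\le C_M\alpha\sum_{j\ne0}\frac{\log(2+|j|)}{j^2}\le C_M\alpha .
\]
Both sums vanish at $\xi=0$ by symmetry.

Let $\delta>0$ be small. If $d\le\delta$, then $T_0\ge c\xi/d^2$, while the terms with $j\ne0$ add up to $O_M(\xi)$. So
\[
\tilde P=(1+O_M(\delta^2+\alpha))\,d^{-\alpha}P_0 .
\]

If $d\ge\delta$, then $|\tilde P-P_0|\le C_{M,\delta}\,\alpha\sin\xi$. For $\xi\le\pi/2$ this follows from the bounds above and $|T_0|\le C_\delta\xi$. For $\xi\ge\pi/2$ it holds because $\tilde P-P_0$ vanishes at $\pi$ and has derivative $O_M(\alpha)$ on $[\pi/2,\pi]$. In this region we also have $P_0\ge c_M\sin\xi$ and $d^{-\alpha}=1+O_{M,\delta}(\alpha)$. The lemma follows by choosing first $\delta$ and then $\eta$ small.
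\end{proof}

\begin{thebibliography}{99}

\bibitem{AFT} C.~J. Amick, L.~E. Fraenkel and J.~F. Toland, On the Stokes conjecture for the wave of extreme form, \emph{Acta Math.} 148 (1982).

\bibitem{BXX} C. Bai, L. Xue and Z. Xue, Sharp existence threshold and geometry of graph-type Sadovskii patches for the generalized SQG equation, arXiv:2612.35286.

\bibitem{Bu} J. Burbea, Motions of vortex patches, \emph{Lett. Math. Phys.} 6 (1982).

\bibitem{CCG} A. Castro, D. C\'ordoba and J. G\'omez-Serrano, Existence and regularity of rotating global solutions for the generalized surface quasi-geostrophic equations, \emph{Duke Math. J.} 165 (2016).

\bibitem{Da} E.~N. Dancer, Global solution branches for positive mappings, \emph{Arch. Rational Mech. Anal.} 52 (1973).

\bibitem{DZ} G.~S. Deem and N.~J. Zabusky, Vortex waves: stationary ``V states'', interactions, recurrence, and breaking, \emph{Phys. Rev. Lett.} 40 (1978).

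\bibitem{HH} Z. Hassainia and T. Hmidi, On the V-states for the generalized quasi-geostrophic equations, \emph{Comm. Math. Phys.} 337 (2015).

\bibitem{HMW} Z. Hassainia, N. Masmoudi and M.~H. Wheeler, Global bifurcation of rotating vortex patches, \emph{Comm. Pure Appl. Math.} 73 (2020).

\bibitem{dHHH} F. de la Hoz, Z. Hassainia and T. Hmidi, Doubly connected V-states for the generalized surface quasi-geostrophic equations, \emph{Arch. Ration. Mech. Anal.} 220 (2016).

\bibitem{HTZ} D. Huang, J. Tong and X. Zheng, Uniformly rotating vortex patches with 90-degree corners, arXiv:2608.13134.

\bibitem{JJ} J. Jeon and I.-J. Jeong, On evolution of corner-like gSQG patches, arXiv:2209.10140.

\bibitem{KN} G. Keady and J. Norbury, On the existence theory for irrotational water waves, \emph{Math. Proc. Cambridge Philos. Soc.} 83 (1978).

\bibitem{Ov} E.~A. Overman II, Steady-state solutions of the Euler equations in two dimensions II. Local analysis of limiting V-states, \emph{SIAM J. Appl. Math.} 46 (1986).

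\bibitem{To} J.~F. Toland, On the existence of a wave of greatest height and Stokes's conjecture, \emph{Proc. Roy. Soc. London Ser. A} 363 (1978).

\bibitem{WZZ} Y. Wang, G. Zhang and M. Zhou, Boundary regularity of uniformly rotating vortex patches and an unstable elliptic free boundary problem (2026).

\bibitem{WOZ} H.~M. Wu, E.~A. Overman II and N.~J. Zabusky, Steady-state solutions of the Euler equations in two dimensions: rotating and translating V-states with limiting cases. I, \emph{J. Comput. Phys.} 53 (1984).

\end{thebibliography}

\end{document}
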